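# The critical Brownian thorn and the fastest escape of planar dynamical random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brownian motion in $\mathbb R^3$ misses some congruent copy of the thorn of width $z\exp(-b\sqrt{\log z})$ if and only if $b\ge\sqrt2$. This determines the threshold left open by Adelman, Burdzy and Pemantle. A planar dynamical random walk has exceptional times at which $|S_n|\ge\sqrt n\exp(-c\sqrt{\log n})$ for all large $n$ if and only if $c\ge1$. We compute the Hausdorff dimensions of both exceptional sets, and the dimension spectrum of the consistently late points of Brownian motion on a compact surface. All three results follow from one theorem.

## 1. Results

Throughout, $\dim$ is Hausdorff dimension.

### Thorns

For a positive increasing function $\omega$, the *thorn* of width $\omega$ is
$$\{(x,y,z):x^2+y^2+z^2\ge1,\ \sqrt{x^2+y^2}\le\omega(|z|)\}.$$
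Brownian motion $W$ in $\mathbb R^3$ hits any fixed thorn almost surely. Adelman, Burdzy and Pemantle [ABP] studied when it misses a *random* congruent copy. They proved:

* It does if $\omega$ is regular and $\int^\infty dz/(z\log^2(z/\omega(z)))<\infty$. An example is $\omega(z)=z\exp(-(\log z)^{1/2+\varepsilon})$.
* It does not if $\omega(z)=z\exp(-b\sqrt{\log z})$ with $b$ sufficiently small.

They expected neither bound to be sharp, and remarked that they could find no width distinguishing one-sided from two-sided thorns. I know of no later improvement.

**Theorem 1.** Fix $b>0$, and let $\mathcal C_b$ be a thorn with $\omega(z)=z\exp(-b\sqrt{\log z})$ for large $z$. Let $\mathcal V_b$ be the set of axis directions of the congruent copies of $\mathcal C_b$ that are disjoint from $W[0,\infty)$. Almost surely:

* if $b<\sqrt2$, then $\mathcal V_b=\emptyset$;
* if $b\ge\sqrt2$, then $\mathcal V_b\ne\emptyset$ and $\dim\mathcal V_b=2-4/b^2$.

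For the one-sided thorn $\mathcal C_b\cap\{z\ge0\}$, the same holds with critical value $1$ and dimension $2-2/b^2$.

So the integral condition of [ABP] is not necessary, and every $b\in[1,\sqrt2)$ distinguishes the two kinds of thorn.

### Dynamical random walks

Take i.i.d. steps with law $\nu$ on $\mathbb R^2$, and resample each step at the rings of its own rate-one Poisson clock. Let $S_n(t)$ be the sum of the first $n$ steps at time $t$. This model is due to Benjamini, Häggström, Peres and Steif [BHPS].

Hoffman [H] proved their conjecture that simple random walk on $\mathbb Z^2$ has exceptional times of transience; see also [AH]. As the limit of his method he states the escape rate $n^{1/2-1/(\log n)^{1/4+\varepsilon}}=\sqrt n\exp(-(\log n)^{3/4-\varepsilon})$. We find the sharp exponent and the sharp constant.

**Theorem 2.** Suppose $\nu$ has mean zero, nonsingular covariance and a finite $p$th moment for some $p>2$. Fix $c>0$. Almost surely the set
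$$\{t\in[0,1]:|S_n(t)|\ge\sqrt n\,e^{-c\sqrt{\log n}}\text{ for all large }n\}$$
is empty if $c<1$, and is nonempty with dimension $1-c^{-2}$ if $c\ge1$.

### Consistently late points

Let $\mathcal S$ be a smooth compact connected Riemannian surface of area $A$, without boundary. Let $\mathcal T(x,\varepsilon)$ be the time at which Brownian motion on $\mathcal S$ first comes within distance $\varepsilon$ of $x$. Dembo, Peres, Rosen and Zeitouni [DPRZ] proved that $\sup_x\mathcal T(x,\varepsilon)/\log^2\varepsilon\to2A/\pi$; see [DRZ] for a limit law on the torus. In these results the maximizing point may change with $\varepsilon$. A single point can sustain exactly one quarter of this delay at all scales.

**Theorem 3.** Let $\mathcal L(x)=\liminf_{\varepsilon\to0}\mathcal T(x,\varepsilon)/\log^2\varepsilon$. For each $a\in(0,\frac12]$, almost surely
$$\max_x\mathcal L(x)=\frac A{2\pi},\qquad\dim\Big\{x:\mathcal L(x)=\frac{aA}\pi\Big\}=2-4a.$$

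### Method

The starting point is the approach of Khoshnevisan, Levin and Méndez-Hernández [KLM]. They condition on the clocks to compare a dynamical walk with the Ornstein–Uhlenbeck process on Wiener space, and detect exceptional times through moments of an occupation measure, split at the correlation window. Section 6 turns their comparison into a strong approximation. The analogy between thorns, Wiener space and dynamical walks was noted in [ABP] and [H].

Our problem has a correlation window at every scale. We weight the occupation measure by an exponential martingale and truncate it scale by scale, in the spirit of [DPRZ] and of Berestycki's treatment of multiplicative chaos [B]. The matching obstruction is a new pathwise identity, (3.3) below.

## 2. The general theorem

Let $d\in\{1,2\}$, $K=[0,1]^d$ and $\varrho=\varrho(s,t)=|s-t|^{d/2}$. Let $R_u(t)\ge0$, for $u\ge0$ and $t\in K$, be jointly continuous and adapted to a filtration $(\mathcal F_u)$. Assume that $u\mapsto R_u(\cdot)$ is stationary and ergodic. Put $\kappa_u(t)=-\log R_u(t)$. We make three assumptions, with uniform constants.

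**(H1)** For each fixed $t$, almost surely $\kappa_u(t)$ is finite for all $u$, and
$$d\kappa=\tfrac12du+dN,\qquad d\langle N\rangle=\Gamma\,du,$$
where $N=N(t)$ is a continuous local martingale. Moreover $\Gamma\le Ce^{2\kappa_+}$ always, and $\Gamma\ge e^{2\kappa}/C$ when $\kappa\ge0$.

**(H2)** For $i,j\ge0$ and $s\ne t$,
$$P(\kappa_{u+1}(t)>i\mid\mathcal F_u)\le Ce^{-2i},$$
$$P(\kappa_{u+1}(t)>i,\ \kappa_{u+1}(s)>j\mid\mathcal F_u)\le Ce^{-2i-2j}\varrho^{-2}.$$
Also $P(\kappa_{u+1}(t)<-i\mid\mathcal F_u)\le Ce^{-2i}$ on $\{\kappa_u(t)\ge-i\}$.

**(H3)** For each $s,t$ there is a process $Z\ge0$, with $\|\sup_{[n,n+1]}Z\|_p\le C_p\varrho$ for all $n$ and all $p<\infty$, such that
$$|R_u(t)-R_u(s)|\le Z_u,\qquad d\langle N(t)-N(s)\rangle_u\le\frac{Z_u^2\,du}{\min(R_u(t),R_u(s),1)^4}.$$

Define $\Lambda(t)=\limsup_{u\to\infty}\kappa_u(t)/\sqrt u$. Let $E_c$ be the set of $t$ such that $\Lambda(t)=c$, $R_u(t)>0$ for all $u\ge0$, and
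$$u^{-1/5}\big(c\sqrt u-\kappa_u(t)\big)\to\infty.\tag{2.1}$$

**Theorem 4.**

1. Almost surely $\Lambda\ge1$ on $K$, and $\dim\{\Lambda\le c\}\le d(1-c^{-2})$ for all $c\ge1$.
2. For each $c\ge1$, almost surely $E_c\ne\emptyset$ and $\dim E_c=d(1-c^{-2})$.

We use standard stochastic calculus [RY], taking jointly measurable versions of processes that depend on $t$. We also use the following energy inequality [DM, Ch. VI].

**(E)** Let $A$ be continuous, adapted and increasing on $[n,n+1]$, with $A_n=0$. If $E[A_{n+1}-A_\tau\mid\mathcal F_\tau]\le\alpha$ for all stopping times $\tau\in[n,n+1]$, then $E[e^{A_{n+1}/(2\alpha)}\mid\mathcal F_n]\le2$.

## 3. Proof of Theorem 4(1)

The first lemma says that functionals which see only depths $\kappa\le k+1$ are nearly constant on windows where $\varrho\ll e^{-k}$.

**Lemma 5.** Let $k\ge1$. Let $g(u,\kappa)$ vanish for $\kappa\ge k+1$, be bounded by $1/u$ in absolute value, and be $(1/u)$-Lipschitz in $\kappa$. Let $I_T(t)$ be either
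$$\int_1^Tg(u,\kappa_u(t))\,dN_u(t)\quad\text{or}\quad\int_1^Tu^{-1}g(u,\kappa_u(t))\,d\langle N(t)\rangle_u.$$
Then $t\mapsto I(t)$ has a continuous version with values in $C[1,\infty]$. For $p>2$ and every cube $K'\subset K$ of side $\delta$,
$$\Big\|\sup_{s,t\in K'}\sup_T|I_T(t)-I_T(s)|\Big\|_p\le C_pk^2e^k\delta^{d/2}.$$

*Proof.* Put $D=e^{\min(\kappa_+,k)}$. Define $\phi$ by $\phi(-\infty)=0$ and
$$\phi'(\kappa)=(k+\tfrac12)e^\kappa\quad(\kappa<0),\qquad\phi'(\kappa)=\int_\kappa^\infty e^{-2(j-k)_+}dj\quad(\kappa\ge0).$$
Then $0\le\phi\le Ck^2$. By (H1), the drift of $\phi(\kappa_u)$ is at most $Ck-D^2/C$. Hence (E) gives
$$\Big\|\int_n^{n+1}D_u^2\,du\Big\|_p\le C_pk^2.\tag{3.1}$$
In particular $I_T(t)$ converges as $T\to\infty$.

Mark quantities at $s$ with a bar. We claim that
$$\Big(\frac d{du}\Big\langle\int g\,dN-\int\bar g\,d\bar N\Big\rangle\Big)^{1/2}\le\frac{Ce^kZ}u(D+\bar D),\qquad|g\Gamma-\bar g\bar\Gamma|\le\frac{Ce^kZ}u(D^2+\bar D^2).$$
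If $Z\ge e^{-k-2}$, bound the two terms in each difference separately.

Suppose $Z<e^{-k-2}$. Unless $g=\bar g=0$, we may assume by symmetry that $R\ge e^{-k-1}$. Then $R/2\le\bar R\le2R$, so $|\kappa-\bar\kappa|\le CZD$ and $\Gamma,\bar\Gamma\le CD^2$. By (H3), the square root of $d\langle N-\bar N\rangle/du$ is at most $CZD^2$, and it dominates $|\Gamma^{1/2}-\bar\Gamma^{1/2}|$. Since $D\le e^k$, the claim follows.

Sum over unit intervals, using (3.1), $\sum n^{-2}<\infty$, and the Burkholder–Davis–Gundy, Minkowski and Cauchy–Schwarz inequalities. This gives
$$\big\|\sup_T|I_T(t)-I_T(s)|\big\|_p\le C_pk^2e^k|s-t|^{d/2}.$$
Kolmogorov's continuity theorem, rescaled to $K'$, finishes the proof. ∎

Fix $0<c_0<c$, $0<\alpha<c^{-2}$ and $\varepsilon>0$. Choose a smooth $\zeta$ equal to $1$ on $(-\infty,c_0]$ and to $0$ on $[(c_0+c)/2,\infty)$. Put
$$a(u,\kappa)=-\frac{2\zeta(\kappa/\sqrt u)}{c^2u-\kappa_+^2}.$$
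Then $|a|+|\partial_\kappa a|\le C/u$ for $u\ge1$.

For integers $k\ge1$, let $\chi_k(\kappa)$ equal $1$ for $\kappa\le k$, equal $k(k+1)/\kappa-k$ on $[k,k+1]$, and vanish for $\kappa\ge k+1$. Let $\chi_0=1-\min(\kappa_+,1)$. These functions are $2$-Lipschitz. Since $\sum_{k\ge1}\chi_k/(k(k+1))=1/\max(\kappa,1)$, we have
$$\chi_0+\kappa_+\sum_{k\ge1}\frac{\chi_k}{k(k+1)}=1.\tag{3.2}$$
Using the versions from Lemma 5, define
$$Y_0(T,t)=\int_1^T\chi_0a\,dN-\frac12\int_1^T\chi_0\kappa_+a^2\,d\langle N\rangle,$$
$$Y_k(T,t)=\int_1^T\chi_k\kappa_+a\,dN-\frac12\int_1^T\chi_k\kappa_+^2a^2\,d\langle N\rangle\qquad(k\ge1).$$
Put $\Sigma=Y_0+\sum_{k\ge1}Y_k/(k(k+1))$. Each $Y_k$ is almost surely bounded in $(T,t)$. For $k\ge c\sqrt T$, the value $Y_k(T,t)$ does not depend on $k$. Hence $\Sigma$ is continuous.

**Step 1: $\Sigma$ grows slowly outside a small set.** Divide $K$ into cubes of side $1/\lceil e^{2(1+\varepsilon)k/d}\rceil$. By Lemma 5, the oscillation of $Y_k$ over one cube, uniformly in $T$, has $L^p$ norm at most $C_pk^4e^{-\varepsilon k}$. Take $p$ large and apply Borel–Cantelli. Almost surely, for all large $k$, all these oscillations are at most $1$.

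Call a cube of generation $k$ *bad* if $\sup_TY_k\ge2\alpha k$ at its centre. Because $\chi_k^2\le\chi_k$, the process $e^{Y_k}$ is a supermartingale. The expected number of bad cubes of generation $k$ is therefore at most $Ce^{2(1+\varepsilon-\alpha)k}$.

Let $\mathcal B$ be the set of points lying in bad cubes of infinitely many generations. Almost surely $\mathcal B$ is empty if $\alpha>1+\varepsilon$, and otherwise $\dim\mathcal B\le d(1-\alpha/(1+\varepsilon))$.

For $t\notin\mathcal B$ we have $\sup_TY_k(T,t)\le2\alpha k+1$ for all large $k$. Splitting the sum at $k=\lceil c\sqrt T\rceil$ gives
$$\Sigma(T,t)\le\alpha\log T+O(1).$$

**Step 2: avoidance forces $\Sigma$ to grow faster.** By (3.2),
$$d\Sigma=a\,dN-\tfrac12\kappa_+a^2\,d\langle N\rangle.$$
In the region $\kappa<c_0\sqrt u$ we have $\partial_\kappa a=-\kappa_+a^2$. Put $F(u,\kappa)=\int_0^\kappa a(u,j)\,dj$. If $\kappa_u(t)<c_0\sqrt u$ on $[u_1,T]$, Itô's formula gives
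$$\Sigma(T,t)-\Sigma(u_1,t)=F(T,\kappa_T)-F(u_1,\kappa_{u_1})-\int_{u_1}^T\partial_uF\,du+\int_{u_1}^T\frac{du}{c^2u-(\kappa_u)_+^2}.\tag{3.3}$$
The hypothesis is an open condition on $t$, and both sides are continuous in $t$. So (3.3) extends from rational $t$ to all $t$ simultaneously.

In this region $F\ge-Cu^{-1/2}$ and $\partial_uF\le Cu^{-3/2}$. (For $\kappa<0$ we have $F\ge0$ and $\partial_uF\le0$.) Thus $\Lambda(t)<c_0$ implies
$$\Sigma(T,t)\ge c^{-2}\log T-O(1).$$

Since $\alpha<c^{-2}$, the two steps show that $\{\Lambda<c_0\}\subset\mathcal B$. Letting the parameters range over the rationals proves Theorem 4(1). ∎

## 4. Proof of Theorem 4(2)

### 4.1 The weights

Fix $c\ge1$ and a large integer $h_0$, and put $n_0=\lceil h_0^2/c^2\rceil$. Tile $(n_0,\infty)$ by consecutive left-open blocks of lengths
$$L_h=\lceil2h/c^2+\sqrt h\,\rceil,\qquad h=h_0,h_0+1,\dots,$$
and let $h(u)=h$ on block $h$. For large $h_0$ we have $c\sqrt u/2\le h(u)\le2c\sqrt u$ throughout. Also $u=h^2/c^2+\frac23h^{3/2}+O(h)$, so
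$$c\sqrt u-h(u)\asymp u^{1/4}\qquad(u\to\infty).\tag{4.1}$$

Let $\lambda=1/100$ and $q=1+\lambda$. Define $\Phi=0$ on $(-\infty,0]$ and
$$\Phi'(\kappa)=2\kappa+2\lambda\min(\kappa,\kappa^{3/4})\qquad(\kappa>0).$$
The main term determines the constant. The small correction lets us include the critical case.

On block $h$, for $\kappa<h$, put
$$f(\kappa)=1-\frac{\Phi(\kappa)}{\Phi(h)},\qquad\beta=\frac{f'}f,\qquad V=-\frac{f'+\Gamma f''}{2f}.$$
Both $\beta$ and $V$ vanish for $\kappa<0$. For $0<\kappa<h$, the bounds $2\le\Phi''\le2q$ give
$$\frac{2\kappa}{q(h^2-\kappa^2)}\le-\beta,\qquad0\le V\le\frac{q(\Gamma+\kappa)}{h^2-\kappa^2},\tag{4.2}$$
$$|f'|\le3\kappa/h^2,\qquad1-f\le2\kappa^2/h^2,\qquad f\ge1-\kappa/h.\tag{4.3}$$

Fix $t$, and let $\ell^k$ be the semimartingale local time of $\kappa$ at $k$. Let $\sigma=\sigma(t)$ be the first $u\ge n_0$ at which one of the following occurs. In (b)–(d), $u\in(n,n+1]$ with $n\ge n_0$ an integer, and $C_1$ is a large constant.

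* **(a)** $u$ is an integer and $|\kappa_u|>\log u$.
* **(b)** $f(\kappa_u)\le n^{-2}$.
* **(c)** $\int_{(n-1)\vee n_0}^uV\ge\frac25\log n$.
* **(d)** $\frac k{h^2-k^2}(\ell^k_u-\ell^k_n)\ge C_1\frac{k^2}{h^2}\log n$ for some integer $1\le k<h$.

Let $M$, $M^{\le k}$ and $M^{>k}$ be the stochastic exponentials of the integrals of $\beta$, $\beta1_{\kappa\le k}$ and $\beta1_{\kappa>k}$ against $dN$ over $[n_0,u\wedge\sigma]$. They equal $1$ for $u\le n_0$, and $M=M^{\le k}M^{>k}$.

On $\{\sigma>n\}$, for $n\le u\le(n+1)\wedge\sigma$, Itô's formula gives
$$\frac{M_u}{M_n}=\frac{f(\kappa_u)}{f(\kappa_n)}\exp\int_n^uV.\tag{4.4}$$
For integers $1\le k<h$, put $f_k=\min(1,f/f(k))$. The Itô–Tanaka formula gives
$$\frac{M^{>k}_u}{M^{>k}_n}=\frac{f_k(\kappa_u)}{f_k(\kappa_n)}\exp\Big(\int_n^uV1_{\kappa>k}+\frac{k(\ell^k_u-\ell^k_n)}{h^2-k^2}\Big).\tag{4.5}$$
For $k\ge h$, the process $M^{>k}$ is constant on the block.

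By rule (a), $f_k(\kappa_n)\ge f(\kappa_n)\ge\frac12$ on $\{\sigma>n\}$. So $M$ and $M^{>k}$ are bounded martingales on bounded intervals, and
$$M_{n+1}/M_n\le2n^{2/5}.\tag{4.6}$$

Fix an integer $T>n_0$ and let $dQ=M_T\,dP$. No constant below depends on $T$ or $t$. Under $Q$, up to time $\sigma\wedge T$, the process $\widetilde N=N-\int\beta\Gamma\,du$ is a local martingale. The drift of $\phi(\kappa_u)$ is then
$$\mathcal A\phi=\tfrac12\phi'+\Gamma(\tfrac12\phi''+\beta\phi')=\tfrac12\phi'+\tfrac12\Gamma f^{-2}(f^2\phi')'.$$

### 4.2 One-point estimates

**Lemma 6.** If $C_1$ and $h_0$ are large enough, then $Q(\sigma\le T)\le\frac14$.

*Proof.* Constants in this proof do not depend on $h_0$. By stationarity, continuity of $R_0$ and (H2), $Q(\sigma=n_0)$ tends to $0$ uniformly in $t$ as $h_0\to\infty$. It remains to bound $Q(n<\sigma\le n+1)$ by a summable sequence. We treat the four rules in turn.

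*Rule (a)* contributes at most $Cn^{-8/5}$, by (H2) and (4.6).

*Rule (b)* contributes at most $2n^{-8/5}$, because this bounds $M_{n+1}/M_n$ when (b) stops the process.

*Rule (c).* With $y=\kappa/h$, let $\phi=1+30y-3y^2$ on $[0,h]$, and let $\phi=1+30(e^\kappa-1)/h$ for $\kappa<0$. This function is $C^1$, and $1-30/h\le\phi\le28$. For $0\le y\le1$,
$$-3(1-y^2)-\frac{2y(30-6y)}q+\frac{3q}2\phi\le-1-13y+11y^2\le-1.$$
By (4.2), for $0<\kappa<h$,
$$(\mathcal A+\tfrac32V)\phi\le\frac{15}h+\frac{43\kappa-\Gamma}{h^2-\kappa^2}\le\frac Ch.$$
The last step holds because, by (H1), the numerator is positive only for bounded $\kappa$. The bound $C/h$ also holds for $\kappa<0$.

It follows that $\phi(\kappa_u)\exp(\frac32\int_n^uV-C(u-n)/h)$, stopped at $\sigma$, is a $Q$-supermartingale on $[n,n+1]$. Put $A_n=\int_{n\wedge\sigma}^{(n+1)\wedge\sigma}V$ and $A_{n_0-1}=0$. Since $\kappa_n\le\log n$ on $\{\sigma>n\}$,
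$$E_Q[e^{3A_n/2}\mid\mathcal F_n]\le1+Cn^{-1/2}\log n.$$
Markov's inequality, applied to $e^{3(A_{n-1}+A_n)/2}-1\ge0$, gives
$$Q(A_{n-1}+A_n\ge\tfrac25\log n)\le\frac{Cn^{-1/2}\log n}{n^{3/5}-1}\le Cn^{-11/10}\log n.$$

*Rule (d).* Now let $\phi(\kappa)$ equal $(e^\kappa-1)(h-k)/h$ for $\kappa<0$, equal $\kappa(h-k)/h$ on $[0,k]$, and equal $k(h-\kappa)/h$ on $[k,h]$. Since $k<h$ are positive integers,
$$k(h-k)/h\ge\tfrac12.\tag{4.7}$$
Hence $|\phi|\le2k(h-k)/h$. Under $P$, the finite-variation part of $d\phi(\kappa)$ is at most $C\,du-\frac12d\ell^k$.

So the left side of (d), stopped at $\sigma$, satisfies the hypothesis of (E) with $\alpha=Ck^2/h^2$. For large $C_1$, each $k$ triggers (d) with conditional $P$-probability at most $2n^{-3}$. By (4.6) and a union bound over $k$, rule (d) contributes at most $Cn^{-2}$. ∎

**Lemma 7.** If $h_0$ is large enough, there are $\eta>0$ and $C_2<\infty$ such that the event
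$$G_T(t)=\{\sigma>T\}\cap\big\{\log M_T^{\le k}\le2k/c^2-\eta k^{3/4}+C_2\text{ for all integers }k\ge1\big\}$$
has $Q$-probability at least $\frac12$.

*Proof.* Fix $k$ and put $\theta=k^{-1/2}/200$. On block $h$, let $m=k\wedge h$. Define $\Psi$ by $\Psi(0)=0$ and
$$\Psi'=J/f^2,\qquad J(\kappa)=\int_{\kappa_+\wedge m}^m\big(f'(j)^2+m^{3/2}h^{-4}\big)\,dj.$$
Put $w=m/(h^2f)$ and $\xi=\beta1_{\kappa\le k}+\Psi'$. Within the block, up to time $\sigma\wedge T$,
$$d\big(\log M^{\le k}+\Psi(\kappa)\big)=\Big[\xi\,d\widetilde N-\frac\theta2\xi^2\Gamma\,du\Big]+\frac12\Big[\Psi'+\theta\xi^2\Gamma-m^{-1/2}w^2\Gamma1_{0<\kappa<m}\Big]du.\tag{4.8}$$

*The second bracket.* Suppose $0<\kappa<m$. By (4.3), $J\le10m^3f/h^4$. Therefore
$$0\le\Psi'\le10(m/h)^2w,\qquad-3w\le\beta\le0,\qquad\theta\xi^2\le\tfrac12m^{-1/2}w^2.$$
Also $\kappa^2\le C\Gamma$ by (H1). For large $h_0$ this gives
$$\Psi'-J(0)\le\Psi'(1-f^2)\le40w^2\kappa^2/h\le\tfrac12m^{-1/2}w^2\Gamma.$$
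So the second bracket is at most $J(0)$ in this range. It vanishes for $\kappa>m$, and it is at most $J(0)+CJ(0)^2$ for $\kappa\le0$. In all cases the last term of (4.8) is at most
$$\Big(\frac12\int_0^mf'(j)^2\,dj+Cm^{5/2}h^{-4}\Big)du.$$
Summed over all blocks, this is at most
$$\int_0^k\Phi'(j)^2\sum_{h>j}\frac{L_h}{2\Phi(h)^2}\,dj+C\sqrt k.\tag{4.9}$$

We have $\Phi(h)=h^2+\frac87\lambda h^{7/4}+O(1)$. As $j\to\infty$, it follows that
$$\Phi'(j)^2=4j^2\big(1+2\lambda j^{-1/4}+O(j^{-1/2})\big),$$
$$\sum_{h>j}\frac{L_h}{2\Phi(h)^2}=\frac1{2c^2j^2}\Big(1-\frac{128}{63}\lambda j^{-1/4}+O(j^{-1/2})\Big).$$
The product is $2c^{-2}(1-\frac2{63}\lambda j^{-1/4}+O(j^{-1/2}))$. So (4.9) is at most $2k/c^2-2\eta k^{3/4}+C\sqrt k$ for some $\eta>0$.

*The boundary terms.* We integrate (4.8) block by block up to $T$. On $\{\sigma>T\}$, rule (a) gives $|\Psi(\kappa_n)|\le Cm^3h^{-4}\log h$ at every integer $n\le T$ in the closure of block $h$. The boundary terms therefore total at most $C\log^2(2k)$.

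*The first bracket.* By the exponential martingale inequality, its integral over $[n_0,\sigma\wedge T]$ exceeds $\theta^{-1}\log(8k^2)$ with $Q$-probability at most $1/(8k^2)$. These probabilities sum to less than $\frac14$.

All error terms are $O(\sqrt k\log(2k))$, hence at most $\eta k^{3/4}+C_2$. Lemma 6 completes the proof. ∎

Fix such an $h_0$ from now on.

### 4.3 The two-point estimate

**Lemma 8.** Let $s\ne t$, $r=\log(4/\varrho)$ and $\tau=\sigma(s)\wedge\sigma(t)$. For every integer $k\ge1$,
$$E\big[M_T^{>k}(t)M_T(s);\ \tau>T\big]\le\exp\big(Ck^Cre^{r-k}\big).$$

*Proof.* Put $\Pi_u=M^{>k}_{u\wedge\tau}(t)M_{u\wedge\tau}(s)$ and $x_n=E\Pi_n$. Then $x_{n_0-1}=x_{n_0}=1$. Both factors are bounded martingales, so
$$x_{n+1}-x_n=E\int_n^{n+1}1_{u<\tau}\,d\langle M^{>k}(t),M(s)\rangle_u.$$
Only intervals with $h>k$ contribute.

Let $u<\tau$ lie in such an interval, and write $\kappa=\kappa_u(t)$ and $\bar\kappa=\kappa_u(s)$. Apply (4.4) and (4.5) on $[n-1,n]$ and on $[n,u]$. Rules (a), (c) and (d) give
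$$M_u(s)|\beta(\bar\kappa)|\le4M_{n-1}(s)\,n^{2/5}|f'(\bar\kappa)|,$$
$$M_u^{>k}(t)|\beta(\kappa)|1_{\kappa>k}\le4M_{n-1}^{>k}(t)\,n^{2/5+Ck^2/n}\,\frac{|f'(\kappa)|}{f(k)}1_{\kappa>k}.$$
By (4.3) and (4.7), $|f'(\kappa)|\le C\kappa_+/n$ and $1/f(k)\le2k$. The Kunita–Watanabe inequality and (H1) now bound the density of the bracket by
$$C\,\Pi_{n-1}\,k\,n^{-6/5+Ck^2/n}\cdot\big(\kappa e^\kappa1_{\kappa>k}\,\bar\kappa_+e^{\bar\kappa}\big).$$
By (H2), the conditional mean of the last factor given $\mathcal F_{n-1}$ is at most
$$C\sum_{i\ge k}\sum_{j\ge0}(i+1)(j+1)e^{j-i}\min(1,e^{-2j}\varrho^{-2})\le Ckre^{r-k}.$$

Since $h>k$, the ratio $k^2/n$ is bounded. If $n\ge10Ck^2$, then $n^{Ck^2/n}\le n^{1/10}$. Otherwise $n^{Ck^2/n}\le C'k^{C'}$. After enlarging $C$ we obtain
$$x_{n+1}\le x_n+Ck^Cre^{r-k}n^{-11/10}x_{n-1}.$$
Iterating this inequality proves the lemma. ∎

### 4.4 Conclusion

Let $\mu_T(dt)=M_T(t)1_{G_T(t)}\,dt$ on $K$. Lemma 7 gives $E\mu_T(K)\ge\frac12$.

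For $s\ne t$, take $k=\lceil r+\sqrt r\,\rceil$. The right side of Lemma 8 is then bounded by a constant. Bounding $M_T^{\le k}(t)$ on $G_T(t)$, we get
$$E\big[M_T(t)1_{G_T(t)}M_T(s)1_{G_T(s)}\big]\le Ce^{2k/c^2-\eta k^{3/4}}\le C|s-t|^{-d/c^2}e^{-\eta r^{3/4}/2}.$$
Put $\gamma=d(1-c^{-2})$. It follows that
$$\sup_TE\iint|s-t|^{-\gamma}\mu_T(ds)\mu_T(dt)<\infty.$$
In particular $E\mu_T(K)^2$ is bounded.

By the Paley–Zygmund and Markov inequalities, there is $\delta>0$ such that, for each $T$, with probability at least $\delta$ the measure $\mu_T$ has mass at least $\frac14$ and $\gamma$-energy at most $1/\delta$. With probability at least $\delta$ this happens for infinitely many $T$.

Normalize these measures and take a weak subsequential limit. Each $\mu_T$ is carried by the closed set $\{t:\kappa_u(t)\le h(u)\text{ for }n_0<u\le T\}$, and these sets decrease in $T$. The limit is thus a probability measure of finite $\gamma$-energy on their intersection. By (4.1), every point of the intersection satisfies (2.1).

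Let $\mathcal E_n$ be the event that the set
$$\{t:\text{(2.1) holds, and }R_u(t)>0\text{ for all }u\ge n\}$$
carries a probability measure of finite $\gamma$-energy. These events are analytic, hence measurable after completion. They increase with $n$, and by stationarity they all have the same probability. Their union is shift-invariant and has positive probability. Ergodicity gives $P(\mathcal E_0)=1$.

Finally, (2.1) implies $\Lambda\le c$. By part (1), the set $\{\Lambda<c\}$ is empty if $c=1$. If $c>1$, it is a countable union of sets of dimension less than $\gamma$, so every measure of finite $\gamma$-energy gives it mass zero. In both cases $E_c$ carries the measure. Hence $E_c$ is nonempty and $\dim E_c\ge\gamma$. Part (1) gives the reverse inequality. ∎

## 5. Surfaces and thorns

### Brownian motion on a surface

Let $B$ have generator $\frac12\Delta$ on $\mathcal S$. Rescale the metric so that the area is $2\pi$. This multiplies distances by a constant and time by $2\pi/A$.

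Let $G$ be a symmetric Green function with $\Delta_yG(x,y)=1-2\pi\delta_x$. By elliptic regularity, $G(x,y)+\log|x-y|$ is smooth near the diagonal in isothermal coordinates. Thus $e^{-G}$ is Lipschitz and comparable to the distance, and
$$|\nabla_yG|\le C/\operatorname{dist}(x,y),\qquad|\nabla_x\nabla_yG|\le C/\operatorname{dist}(x,y)^2.$$
Subtract a large constant from $G$, so that $|\nabla_yG|\asymp e^G$ wherever $G\ge0$.

Start $B$ from normalized area measure, which makes it stationary and ergodic. On a coordinate square, put $R_u(x)=e^{-G(x,B_u)}$ and $d=2$.

* (H1) follows from Itô's formula and the polarity of points.
* For (H2), the time-one heat kernel is bounded and $G$ is bounded below. The two-point event has conditional probability at most $Ce^{-2\max(i,j)}$, and is empty unless $\varrho\le Ce^{-\min(i,j)}$.
* (H3) holds with $Z=C\varrho$, because the derivative bounds give
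$$|\nabla_yG(x,y)-\nabla_yG(x',y)|\le\frac{C\operatorname{dist}(x,x')}{\min(\operatorname{dist}(x,y),\operatorname{dist}(x',y))^2}.$$

Finitely many squares cover $\mathcal S$, and bounded factors in $R$ affect neither $\Lambda$ nor $E_c$. So, in the original metric, Theorem 4 holds on $\mathcal S$ for
$$R_u(x)=\operatorname{dist}(x,B_{Au/(2\pi)}).\tag{5.1}$$

It also holds for any fixed starting point. Indeed, the law of the path after any rational time $\varepsilon>0$ is absolutely continuous with respect to the stationary law. For part (2), use a square not containing the starting point. The path stays away from that square up to some rational time $\varepsilon>0$.

**Proof of Theorem 3.** If $x$ is visited, then $\mathcal L(x)=0$. If $x$ is never visited, inverting the running maximum of $\kappa_u(x)$ in (5.1) gives $\mathcal L(x)=\frac A{2\pi}\Lambda(x)^{-2}$. Apply Theorem 4 with $c=(2a)^{-1/2}$, and with $c=1$ for the maximum. ∎

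### Proof of Theorem 1

The statement is translation invariant, so start $W$ at a unit vector. Use the clock $u=\int_0^r|W_s|^{-2}ds$. By the skew-product decomposition, $W_r/|W_r|$ becomes a Brownian motion on the unit sphere, and $\log|W_r|$ becomes a linear Brownian motion with drift $\frac12$. With $c=b/\sqrt2$, it follows that
$$b\sqrt{\log|W_r|}=c\sqrt u+O(\sqrt{\log u}).\tag{5.2}$$

Project the spherical motion to the projective plane, which has area $2\pi$. Then (5.1) becomes $R_u(v)=\alpha_v(W_r)$, where $\alpha_v(w)$ is the angle between $w$ and the line $\mathbb Rv$.

Let $\mathcal C_b(v)$ be the thorn with centre $0$ and axis $v$, and put $\psi(z)=e^{-b\sqrt{\log z}}$ for $z\ge1$. Since $\psi$ varies slowly, tends to $0$, and satisfies $z\psi(z)\to\infty$, we have:

1. If $w\in\mathcal C_b(v)$, then $\alpha_v(w)\le C\psi(|w|)$.
2. For each $y\in\mathbb R^3$, if $|w|$ is large and $\alpha_v(w)\le\frac12\psi(|w|)$, then $w\in y+\mathcal C_b(v)$.

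The second fact and (5.2) give $\mathcal V_b\subset\{\Lambda\le c\}$. By Theorem 4(1), $\mathcal V_b$ is empty for $b<\sqrt2$. Otherwise its dimension is at most $2(1-c^{-2})=2-4/b^2$.

Now let $b\ge\sqrt2$ and $v\in E_c$. By (2.1) and (5.2), after some time $r_0$ we have $|W_r|\ge1$ and $\alpha_v(W_r)>C\psi(|W_r|)$. On $[0,r_0]$, both $|W_r|$ and $\alpha_v(W_r)$ are bounded away from zero. As $\psi$ decreases to $0$, for all large $L$ we have
$$\alpha_v(W_r)>C\psi(L|W_r|)\quad\text{for every }r\ge0.$$
By the first fact, the dilated path $LW$ misses $\mathcal C_b(v)$.

Thus $E_c$ is an increasing union of sets $E_{c,L}$, $L\in\mathbb N$, with $E_{c,L}\subset\mathcal V_b(LW)$. By scaling and translation invariance, $\mathcal V_b(LW)$ has the law of $\mathcal V_b(W)$. Let $L\to\infty$, and use Theorem 4(2) and the countable stability of dimension. This shows that almost surely $\mathcal V_b\ne\emptyset$ and $\dim\mathcal V_b\ge2-4/b^2$.

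For one-sided thorns, use the angle to a ray and the sphere itself, which has area $4\pi$. The variable $u$ in (5.1) is now half the skew-product clock. So (5.2) holds with $c=b$, and the rest of the proof is unchanged. ∎

## 6. Dynamical random walks

Let $U(r,t)$ be the continuous centred Gaussian field in $\mathbb R^2$ whose coordinates are independent with covariance $\min(r,r')e^{-|t-t'|}$. This is the Ornstein–Uhlenbeck process on planar Wiener space. Put
$$X_u(t)=e^{-u/2}U(e^u,t),\qquad R_u(t)=|X_u(t)|,\qquad d=1.$$
The Gaussian process $u\mapsto X_u(\cdot)$ is stationary and mixing. It satisfies $dX=-\frac12X\,du+dB$, where the driving planar Brownian motions at $s$ and $t$ have correlation $e^{-|s-t|}$.

* (H1) holds with $dN=-X\cdot dB/|X|^2$ and $\Gamma=e^{2\kappa}$.
* Given $\mathcal F_u$, the vector $X_{u+1}(t)$ is Gaussian with mean $e^{-1/2}X_u(t)$ and covariance $(1-e^{-1})I$. Given this vector too, $X_{u+1}(s)$ has density at most $C/|s-t|$. These facts and Chebyshev's inequality give (H2).
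* With $x=X_u(t)$ and $y=X_u(s)$,
$$\frac{d\langle N(t)-N(s)\rangle}{du}=\frac{|x-y|^2+2(1-e^{-|s-t|})\,x\cdot y}{|x|^2|y|^2}.$$
The process $X(t)-X(s)$ is a standard stationary Ornstein–Uhlenbeck process multiplied by at most $\sqrt2\varrho$. So (H3) holds with $Z=|x-y|+2\varrho$.

It remains to transfer Theorem 4 to the walk. Weak convergence of one-dimensional dynamical walks to this field was proved in [KLM] for Gaussian steps and in [KLM2] for steps of finite variance. We need an almost sure rate, which we get by conditioning on the clocks as in [KLM]. Write $\|\cdot\|$ for the supremum over $t\in[0,1]$.

**Lemma 9.** Suppose $\nu$ has mean zero, identity covariance and a finite $p$th moment, where $2<p\le3$. There are $\varepsilon>0$ and a coupling such that almost surely
$$\|S_{\lfloor r\rfloor}-U(r,\cdot)\|=O(r^{1/2-\varepsilon}).$$

*Proof.* Put $\eta=\frac12-\frac1p$.

*Discretization.* The process $e^tS_n(t)$ is a martingale in $t$. The inequalities of Doob and Rosenthal give $E\|S_n\|^p\le Cn^{p/2}$. For $m\le n$ they also give
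$$E\sup_{a\le t\le a+1/m}|S_n(t)-S_n(a)|^p\le C\big((n/m)^{p/2}+n/m\big)\le C(n/m)^{p/2}.$$
So the largest oscillation of $S_n$ over a cell of the grid $t_i=i/m$ has mean at most $Cn^{1/2}m^{-\eta}$. The same bounds hold for $U(n,\cdot)$.

*A Gaussian coupling.* A sum of $j$ independent steps can be coupled to $\sqrt j\,g$, with $g$ standard Gaussian, with mean error at most $Cj^{1/p}$. To see this, smooth a $1$-Lipschitz test function at scale $L$ and replace the steps by Gaussians one at a time (Lindeberg's method). The total error is at most $C(L+jL^{1-p})$. Take $L=j^{1/p}$ and apply Kantorovich duality.

*Conditioning on the clocks.* The rings of each clock divide $\{0,\dots,m\}$ into maximal intervals of grid indices with no ring between them. For an interval $I$, let $N_I$ count the clocks among the first $n$ for which $I$ is one of these intervals. Then $N_I$ is binomial, say with parameters $(n,p_I)$, and
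$$\sum_{I\ni i,i'}p_I=e^{-|t_i-t_{i'}|},\qquad E\big|\sqrt{N_I}-\sqrt{np_I}\big|\le1.$$
Given the clocks, $S_n(t_i)=\sum_{I\ni i}\Xi_I$, where the $\Xi_I$ are independent and $\Xi_I$ is a sum of $N_I$ independent steps.

Conditionally on the clocks, couple each $\Xi_I$ to $\sqrt{N_I}\,g_I$, with the $g_I$ independent standard Gaussians. The vector $(\sum_{I\ni i}\sqrt{np_I}\,g_I)_i$ has exactly the law of $(U(n,t_i))_i$. Extend the coupling to the full fields by regular conditional distributions. With $m=\lceil n^{\eta/3}\rceil$ and $\delta=\eta^2/3$, we get
$$E\|S_n-U(n,\cdot)\|\le C(m^2n^{1/p}+n^{1/2}m^{-\eta})\le Cn^{1/2-\delta}.$$

*Concatenation.* Split the steps in $(2^j,2^{j+1}]$ into $m_j=2^{\lfloor\delta j/2\rfloor}$ equal blocks, and use this coupling independently on each block. The sum of the block errors has mean at most $C2^{j(1-\delta)/2}$. By Doob's inequality in the step variable, the largest fluctuation of either field within one of these blocks has mean at most
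$$Cm_j^{1/p}(2^j/m_j)^{1/2}=C2^{j/2}m_j^{-\eta}.$$
Markov's inequality and Borel–Cantelli prove the lemma for any $\varepsilon<\delta\eta/2$. ∎

**Proof of Theorem 2.** Normalizing the covariance changes $|S_n(t)|$ by bounded factors. The error in Lemma 9 is $o(\sqrt r\,e^{-c\sqrt{\log r}})$ for every $c$. So, with $u=\log r$, the set in Theorem 2 is contained in $\{\Lambda\le c\}$. For $c\ge1$ it contains $E_c$, because the margin in (2.1) absorbs bounded factors. Apply Theorem 4 with $d=1$. ∎
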